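\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Non-classical shocks in driven lattice gases]{Non-classical shocks and failure of the extremal current principle for driven lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional exclusion processes with nearest neighbour jumps, translation invariant rates of finite range, and Bernoulli invariant measures. It is generally expected that in the Euler scaling their density converges to the entropy solution of a scalar conservation law. We show that this is false. For every flux that is neither convex nor concave we construct such a process, with strictly positive rates, whose density stays close to a travelling discontinuity that violates the entropy condition. Convergence to the entropy solution also fails for arbitrarily small perturbations of any process with such a flux, even under local detailed balance. In an explicit example we compute the non-classical limit exactly. For every non-zero flux, including that of the asymmetric simple exclusion, we show that the variational formula for the stationary and the quasi-static current can fail with Liggett boundaries. The proofs combine a maximum principle for the height function with an exact form of the second law.
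\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Driven lattice gases \cite{KLS} are the standard microscopic models for the conservation law
\begin{equation}\label{eq:cl}
\partial_t\rho+\partial_xJ(\rho)=0,
\end{equation}
where $J(\rho)$ is the mean current in the stationary state of density $\rho$. Once shocks appear, \eqref{eq:cl} has many weak solutions, and the basic question is which one the particles select. They are expected to select the entropy solution of Kruzhkov \cite{Kru} in wide generality (cf.\ \cite[Section 1]{QV}). For a system between two reservoirs of densities $\rho_\pm$, the corresponding statement is the \emph{extremal current principle} of Krug \cite{Krug} and Popkov--Sch\"utz \cite{PS}: whatever the local dynamics, the stationary current converges to
\begin{equation}\label{eq:var}
\max_{[\rho_+,\rho_-]}J\quad\text{if }\rho_-\ge\rho_+,\qquad\qquad
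\min_{[\rho_-,\rho_+]}J\quad\text{if }\rho_-\le\rho_+ .
\end{equation}
According to both statements, $J$ determines the macroscopic behaviour.

Both are theorems for attractive systems. Rezakhanlou \cite{Reza} obtained the entropy solution by coupling; see also \cite{BGRS}. Bahadoran \cite{Baha} proved \eqref{eq:var} for the boundary rates of Liggett \cite{Lig75}, which are obtained by projecting the infinite dynamics. Some such adaptation of the reservoirs to the bulk is known to be needed \cite{DME}. De Masi, Marchesani, Olla and Xu \cite{DMOX} showed that the asymmetric simple exclusion (ASEP) follows \eqref{eq:var} quasi-statically when $\rho_\pm$ change slowly. Without attractiveness, the relative entropy method \cite{Yau} works up to the first shock. The compensated compactness method of Fritz \cite{Fritz,FT} goes further, but it adds a symmetric stirring whose rate diverges in the limit.

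In this article we show that, for a fixed non-attractive dynamics, both statements can be false. Our processes have nearest neighbour jumps, translation invariant non-degenerate rates of finite range, and the Bernoulli measures as stationary states. We prove the following.
\begin{enumerate}
\item For \emph{every} flux that is neither convex nor concave, there is such a process in which a discontinuity forbidden by the entropy condition persists at all macroscopic times, up to a prescribed small error (Theorem \ref{thm:shock}).
\item Any process with such a flux can be made to violate the entropy condition by an arbitrarily small change of the rates. The change preserves the flux, the Bernoulli measures and local detailed balance (Theorem \ref{thm:dense}).
\item For a family of processes with four-site rates and a common cubic flux, we compute the hydrodynamic limit from a step profile. It is an undercompressive shock (Theorem \ref{thm:example}).
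\item For \emph{every} non-zero flux, \eqref{eq:var} can fail with Liggett boundaries. For $J=\rho(1-\rho)$, the current can be arbitrarily small at boundary densities in the maximal current phase (Theorem \ref{thm:open}).
\end{enumerate}
Every flux considered here is also the flux of an attractive process with longer jumps, for which both statements hold \cite{Baha}. So the invariant measures and the flux do not determine the macroscopic evolution.

The proof uses the height function, a primitive of $\rho-r$ for a fixed density $r$. The entropy solution erodes a sharp maximum of the height at a speed given by the concave envelope of $J$ at $r$. The second law of thermodynamics only requires a smaller speed $J^*(r)$. The main point of the article is the construction of rates with flux exactly $J$ for which the maximum, whatever the shape of the profile, is eroded almost as slowly as the second law permits. To achieve this we realize part of the flux as a horizontal transport of the height function. This transport does not lower the maximum, and its velocity is chosen so that the Bernoulli measures stay invariant. The system then has almost no entropy left to produce, and the discontinuity cannot open up.

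Non-classical shocks are well known for diffusive--dispersive approximations of \eqref{eq:cl}; see \cite{JMS,LeF}. We are not aware of an earlier derivation from a lattice gas. Several of our tools are borrowed. Lemma \ref{lem:identity} is a fluctuation relation in the spirit of \cite{LS}, whose analogue for last passage percolation appears in \cite{EJS}. Measuring the distance to a shock by relative entropy, up to a shift, is the method of \cite{Leger}. Our Lyapunov function is a sum of the exponential variables of G\"artner \cite{Gar}. Section \ref{sec:local} is a weighted form of the usual one-block estimate \cite{KL}.

We do not prove that a hydrodynamic limit exists, except in Theorem \ref{thm:example}(a). The other statements on the Euler scaling hold for all limit points. We make no claim about the Euler limit for convex or concave fluxes. For a uniformly convex flux, one entropy inequality already characterizes the entropy solution \cite{DOW}, so shocks of our type do not exist.

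\section{Driven lattice gases}\label{sec:model}

Let $\Omega=\{0,1\}^\Z$. We write $\tau_x$ for the shift, $(\tau_x\eta)_y=\eta_{x+y}$, and $\tau_xf=f\circ\tau_x$. The configuration $\eta^{x,x+1}$ is $\eta$ with $\eta_x$ and $\eta_{x+1}$ exchanged, and $\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta)$. For a local function $f$, let $\av f(\rho)$ be its mean under the Bernoulli measure $\nu_\rho$. Put $\chi(\rho)=\rho(1-\rho)$.

A \emph{gradient field} is a local function $E$, not depending on $\eta_0,\eta_1$, such that
\begin{equation}\label{eq:grad}
(\eta_1-\eta_0)E=\tau_1\Theta-\Theta
\end{equation}
for some local function $\Theta$, which we call a potential of $E$.

\begin{defin}
A lattice gas is a pair of local functions $c^\pm$, not depending on $\eta_0,\eta_1$, such that $E=c^+-c^-$ is a gradient field and at least one of the following holds:
\begin{enumerate}[(i)]
\item $c^+>0$ and $c^->0$ (positive rates);
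\item $c^+=pc$ and $c^-=(1-p)c$, with $c>0$ and a constant $p\in[0,1]\setminus\{\frac12\}$ (local detailed balance).
\end{enumerate}
\end{defin}

With $c_x^\pm=\tau_xc^\pm$, the generator and the microscopic currents are
\begin{equation*}
\begin{aligned}
Lf=\sum_{x\in\Z}c_x\nabla_xf,\qquad c_x&=c_x^+\eta_x(1-\eta_{x+1})+c_x^-\eta_{x+1}(1-\eta_x),\\
j_x&=c_x^+\eta_x(1-\eta_{x+1})-c_x^-\eta_{x+1}(1-\eta_x).
\end{aligned}
\end{equation*}
The process $\eta(t)$ is Feller and the local functions form a core \cite{Lig85}. Condition \eqref{eq:grad} reads
\begin{equation}\label{eq:tele}
c_x(\eta^{x,x+1})-c_x(\eta)=\tau_{x+1}\Theta-\tau_x\Theta .
\end{equation}
This is the usual condition for the invariance of all the $\nu_\rho$; see \cite[Section 2]{QV}. The \emph{flux} of the gas is $J=\av{j_0}=\chi\av E$. It is a polynomial vanishing at $0$ and $1$, and we call any such polynomial a flux. The ASEP is case (ii) with $c=1$.

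\subsection{Liggett boundaries}

Fix $a>0$, $T>0$ and continuous functions $\rho_\pm:[0,T]\to[0,1]$. Extend $\eta\in\{0,1\}^{\{1,\dots,N\}}$ to $\eta\oplus\xi\in\Omega$, where the $\xi_x$ are independent, with mean $\rho_-(t)$ for $x\le0$ and $\rho_+(t)$ for $x>N$. As in \cite{Lig75,Baha}, for $f=f(\eta_1,\dots,\eta_N)$ set
\begin{equation*}
L_{N,t}f(\eta)=\E_\xi\big[Lf(\eta\oplus\xi)\big].
\end{equation*}
If $\rho_-=\rho_+=\rho$ is constant, $\nu_\rho$ is stationary. The quasi-static dynamics is generated by $N^{1+a}L_{N,t}$, $t\in[0,T]$; for the ASEP it is the one studied in \cite{DMOX}. Its \emph{current} $\mathcal J_N$ is the net number of particles that enter from the left during $[0,T]$, divided by $N^{1+a}T$. Counting at any other bond changes $\mathcal J_N$ by $O(N^{-a})$.

\subsection{An example}

For $0<\ve<1$ let
\begin{equation}\label{eq:ex}
c^+=\ve+1-\eta_2,\qquad c^-=\ve+\eta_{-1}.
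\end{equation}
This is the symmetric exclusion at rate $\ve$, together with the moves $100\to010$ and $101\to110$ at rate one. (These moves are the two Knuth relations \cite{Knuth} on a binary alphabet.) Here
\begin{equation}\label{eq:extheta}
\Theta=\eta_0-\eta_{-1}\eta_0-\eta_0\eta_1+\eta_{-1}\eta_1,\qquad J(\rho)=\rho(1-\rho)(1-2\rho),
\end{equation}
for every $\ve$. The basic example of \cite{QV} has the same field $E$ and a different symmetric part.

\section{Macroscopic evolution}\label{sec:results}

\subsection{Classical and non-classical shocks}

For $\rho_-\ne\rho_+$, let $S_y$ be the profile equal to $\rho_-$ on $(-\infty,y]$ and to $\rho_+$ on $(y,\infty)$. Let $\ell$ be the affine function that agrees with $J$ at $\rho_\pm$, and let $\sigma$ be its slope. Then $t\mapsto S_{\sigma t}$ is a weak solution of \eqref{eq:cl}. It is the entropy solution if and only if Oleinik's condition holds:
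\begin{equation}\label{eq:oleinik}
(\rho_+-\rho_-)(J-\ell)\ge0\quad\text{between $\rho_-$ and $\rho_+$}.
\end{equation}
Otherwise the shock is called \emph{non-classical}. We use two more standard facts \cite{Kru,LeF}. Entropy solutions contract $L^1$ distances. The entropy solution issued from $S_0$ is a function of $x/t$; for $\rho_->\rho_+$, this function is the inverse of the derivative of the concave envelope of $J$ on $[\rho_+,\rho_-]$.

For $u,u'\in(0,1)$ define the averages
\begin{equation*}
\bar\rho(u,u')=\frac{\int_u^{u'}\rho\,\chi(\rho)^{-1}d\rho}{\int_u^{u'}\chi(\rho)^{-1}d\rho},\qquad
\bar J(u,u')=\frac{\int_u^{u'}J(\rho)\chi(\rho)^{-1}d\rho}{\int_u^{u'}\chi(\rho)^{-1}d\rho},
\end{equation*}
extended by continuity to $u=u'$. For $r\in(0,1)$, let $J^*(r)$ and $J_*(r)$ be the supremum and the infimum of $\bar J(u,u')$ over the pairs with $\bar\rho(u,u')=r$. Let $\hat J$ be the concave envelope of $J$ on $[0,1]$.

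\begin{defin}
A pair $(\rho_-,\rho_+)\in(0,1)^2$, with $r=\bar\rho(\rho_-,\rho_+)$, is extremal if either $\rho_->\rho_+$ and $\bar J(\rho_-,\rho_+)=J^*(r)$, or $\rho_-<\rho_+$ and $\bar J(\rho_-,\rho_+)=J_*(r)$.
\end{defin}

The next lemma is elementary and is proved in the appendix.

\begin{lem}\label{lem:pairs}
Let $J\ne0$ be a flux.
\begin{enumerate}[(a)]
\item We have $\max\{J(r),0\}\le J^*(r)\le\hat J(r)$. If $\max\{J(r),0\}<\hat J(r)$, then $J^*(r)<\hat J(r)$.
\item If $J$ is neither convex nor concave on $[0,1]$, it has an extremal pair.
\item An extremal pair satisfies $\int_{\rho_-}^{\rho_+}(J-\ell)\chi^{-1}d\rho=0$ and violates \eqref{eq:oleinik}.
\end{enumerate}
\end{lem}

The integral in (c) is the rate at which the shock produces thermodynamic entropy.

\subsection{Euler scaling}

A \emph{profile} with \emph{end states} $\rho_\pm$ and \emph{width} $M\ge0$ is a piecewise continuous function $\rho^0:\R\to[0,1]$ equal to $\rho_-$ on $(-\infty,-M]$ and to $\rho_+$ on $(M,\infty)$. It may be smooth; for $M=0$ it is the step $S_0$. Let $\PP_N$ be the law of the process on $\Z$ started from the product measure with densities $\rho^0(x/N)$. The empirical density
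\begin{equation*}
\zeta_N(\cdot,t)=\sum_{x\in\Z}\eta_x(Nt)\,\mathbf 1_{(\frac{x-1}N,\frac xN]}
\end{equation*}
takes values in $L^\infty(\R;[0,1])$, which is compact and metrizable in the weak-$\star$ topology. A \emph{limit point at time $t$} is a subsequential limit of the laws of $\zeta_N(\cdot,t)$.

We say that a gas \emph{violates the entropy condition} at $(\rho_-,\rho_+)$ if there is $t_0$ with the following property. For every profile with these end states, of any width $M$, and every $t>t_0M$, the entropy solution at time $t$ lies outside the support of every limit point at time $t$.

\begin{thm}[Non-classical shocks]\label{thm:shock}
Let $(\rho_-,\rho_+)$ be an extremal pair of a flux $J\ne0$; such a pair exists whenever $J$ is neither convex nor concave. For every $\delta>0$ there are a lattice gas with positive rates and flux $J$, and a constant $t_0$, such that the following holds. For every profile with end states $\rho_\pm$ and width $M$, and every $t>t_0M$, all limit points at time $t$ are concentrated on
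\begin{equation}\label{eq:close}
\Big\{u:\ \int_\R|u(x)-S_{\sigma t}(x)|^2dx\le\delta t\Big\}.
\end{equation}
If $\delta$ is small enough, this gas violates the entropy condition at $(\rho_-,\rho_+)$.
\end{thm}

We call $\tilde c^\pm$ a \emph{$\delta$-perturbation} of the gas $c^\pm$ if it is a lattice gas with the same flux, $\|\tilde c^\pm-c^\pm\|_\infty\le\delta$, and it satisfies local detailed balance with the same $p$ whenever $c^\pm$ does.

\begin{thm}[Small perturbations]\label{thm:dense}
Consider a lattice gas whose flux is neither convex nor concave. For every $\delta>0$ it has a $\delta$-perturbation that violates the entropy condition at some $(\rho_-,\rho_+)\in(0,1)^2$.
\end{thm}

\begin{rem}
The rates in these theorems do not depend on $N$. Their range is finite, but it is large and depends on $\delta$. The next theorem shows that a large range is not needed for the phenomenon.
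\end{rem}

\begin{thm}[The example]\label{thm:example}
Consider the rates \eqref{eq:ex}.
\begin{enumerate}[(a)]
\item Start from the step profile with $(\rho_-,\rho_+)=(0,1-\ve)$. Then $\zeta_N(\cdot,t)\to S_{\sigma t}$ in probability for all $t>0$, with $\sigma=-\ve(1-2\ve)$. For $\ve<\frac14$ this shock is non-classical.
\item Let $0<\rho<\frac12$ and $\delta>0$. The pair $(\rho,1-\rho)$ is extremal, and for all small $\ve$ the gas \eqref{eq:ex} satisfies the conclusions of Theorem \ref{thm:shock} for this pair.
\end{enumerate}
\end{thm}

\begin{rem}
In (a) we have $J(u)-\ell(u)=2u(u-\frac12-\ve)(u-1+\ve)$. For $\ve<\frac14$ both characteristic speeds exceed $\sigma$, so the shock is undercompressive. As $\ve$ ranges over $(0,\frac14)$, the flux does not change, and every non-classical shock from $0$ to a density in $(0,1)$ occurs as a limit.
\end{rem}

\subsection{Quasi-static scaling}

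Assume $\max J>0$. Up to a reflection this covers every flux $J\neq0$. We consider boundary densities such that
\begin{equation}\label{eq:bd}
\rho_-(t)\ge1-\omega,\qquad\rho_+(t)\le\omega,\qquad t\in[0,T].
\end{equation}
For small $\omega$, formula \eqref{eq:var} predicts $\mathcal J_N\to\max J$.

\begin{thm}[Liggett boundaries]\label{thm:open}
Let $J$ be a flux with $\max J>0$, and let $\delta>0$.
\begin{enumerate}[(a)]
\item There are a lattice gas with positive rates and flux $J$, and $\omega>0$, such that \eqref{eq:bd} implies $\PP(\mathcal J_N\le\delta)\to1$.
\item Every lattice gas with flux $J$ has a $\delta$-perturbation for which there are $\omega>0$ and $J_0<\max J$ such that \eqref{eq:bd} implies $\PP(\mathcal J_N\le J_0)\to1$.
\end{enumerate}
Both limits hold for all $a,T>0$ and all initial distributions.
\end{thm}

\begin{rem}
The variables $\mathcal J_N$ are uniformly integrable, so for constant $\rho_\pm$ the same bounds hold for the upper limit of the stationary currents. Part (b) applies to the ASEP. Hence the result of \cite{DMOX} for Liggett boundaries is not stable under small perturbations of the rates.
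\end{rem}

\begin{rem}
For the rates \eqref{eq:ex} the failure of \eqref{eq:var} can be seen directly. Particles exit on the left at rate at most $\ve+\rho_-$, so the stationary current is at least $-\ve-\rho_-$. Formula \eqref{eq:var} gives $-1/(6\sqrt3)$ whenever $\rho_-\le(3+\sqrt3)/6\le\rho_+$.
\end{rem}

\section{Proof of the main theorems}\label{sec:proof}

Here we deduce Theorems \ref{thm:shock}, \ref{thm:dense} and \ref{thm:open} from three statements that are proved later. The reflection $x\mapsto1-x$ preserves the class of lattice gases, changes $J$ into $-J$ and exchanges $\rho_-$ and $\rho_+$. We use it without further comment. Throughout, $A$ is a positive integer.

\subsection{The height function}

Let $W_x(t)$ be the net number of jumps from $x$ to $x+1$ up to the microscopic time $t$. Given $r\in(0,1)$, define $h_x(t)$ by
\begin{equation*}
h_0(t)=-W_0(t),\qquad h_x(t)-h_{x-1}(t)=\eta_x(t)-r .
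\end{equation*}
By conservation of particles, $h_x(t)=h_x(0)-W_x(t)$.

\begin{lem}\label{lem:far}
For every lattice gas, every profile and every $t>0$, if $A$ is large enough then $N^{-1}W_{\pm AN}(Nt)\to J(\rho_\pm)t$ in probability.
\end{lem}

\subsection{Slow erosion of the maximum}

The following proposition is the core of the article.

\begin{prop}\label{prop:main}
Let $J$ be a flux, $r\in(0,1)$ and $\gamma>J^*(r)$. There is a uniformly bounded sequence of gradient fields $E^R$, with $\chi\av{E^R}=J$, that has the following property. Take a lattice gas $c^\pm$ with flux $J$ and field $E$, and constants $\kappa\in(0,1]$, $\theta\in\R$. Suppose that
\begin{equation}\label{eq:rates}
c^{+,R}=c^++\kappa(1+\theta)(E^R-E),\qquad c^{-,R}=c^-+\kappa\theta(E^R-E)
\end{equation}
are lattice gases, with $\inf_R\min(c^{+,R}+c^{-,R})>0$. Then the gas $c^{\pm,R}$ has flux $J$ and satisfies the following.
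\begin{enumerate}[(i)]
\item Fix $0<\rho_+<r<\rho_-<1$. If $R$ is large enough, then for every profile with these end states and width $M$, every $t>M$ and all large $A$,
\begin{equation*}
\PP_N\Big(\max_{|x|\le AN}h_x(Nt)\ge-\big[\kappa\gamma+(1-\kappa)\hat J(r)\big]Nt\Big)\to1 .
\end{equation*}
\item If $R$ is large enough, there is $\omega>0$ such that, under \eqref{eq:bd}, for all $a,T>0$ and all initial distributions,
\begin{equation*}
\PP\big(\mathcal J_N\le\kappa\gamma+(1-\kappa)\max J\big)\to1 .
\end{equation*}
\end{enumerate}
\end{prop}

We apply it with two choices of the parameters.

\emph{First choice.} Take $\kappa=1$, $\theta=0$, $c^-=D$ and $c^+=D+E$, where $E$ is one of the fields $E^R$ and $D=1+\sup_R\|E^R\|_\infty$. Then $c^{+,R}=D+E^R$ and $c^{-,R}=D$ are at least $1$.

\emph{Second choice.} A gas $c^\pm$ is given. Take $\theta=(1-p)/(2p-1)$ if it satisfies local detailed balance, and $\theta=0$ otherwise. In the first case, \eqref{eq:rates} replaces $c$ by $c+\kappa(E^R-E)/(2p-1)$. Since the $E^R$ are uniformly bounded, we can fix $\kappa>0$ so small that the hypotheses of the proposition hold and all the gases \eqref{eq:rates} are $\delta$-perturbations of $c^\pm$.

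\subsection{Stability of the shock}

For $\rho_-\ne\rho_+$ in $(0,1)$ put
\begin{equation}\label{eq:lambda}
\lambda=\int_{\rho_+}^{\rho_-}\frac{d\rho}{\chi(\rho)}=\log\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)},\qquad r=\bar\rho(\rho_-,\rho_+),\qquad\bar J=\bar J(\rho_-,\rho_+).
\end{equation}

\begin{prop}\label{prop:stab}
There is $C$, depending only on $J$ and $\rho_\pm$, with the following property. Let $0<\delta<1/C$. Consider a lattice gas with flux $J$, and a profile with end states $\rho_\pm$ and width $M$. With the notation \eqref{eq:lambda}, suppose that for every $s>M$ there is $A$ such that
\begin{equation}\label{eq:hyp}
\PP_N\Big(\max_{|y|\le AN}\lambda\big(h_y(Ns)+\bar JNs\big)\ge-\delta Ns\Big)\to1 .
\end{equation}
Then for $t>M/\delta$, all limit points at time $t$ are concentrated on $\{u:\|u-S_{\sigma t}\|_2^2\le C\sqrt\delta\,t\}$.
\end{prop}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:shock}]
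We may assume $\rho_->\rho_+$, so that $\lambda>0$ and $\bar J=J^*(r)$. Given $\delta'>0$, apply Proposition \ref{prop:main}(i) with the first choice and $\gamma=\bar J+\delta'/\lambda$. This gives \eqref{eq:hyp} with $\delta'$. For small $\delta'$, Proposition \ref{prop:stab} yields \eqref{eq:close}.

By Lemma \ref{lem:pairs}(c) and self-similarity, the entropy solution issued from $S_0$ is at squared $L^2$ distance $\delta_0t$ from $S_{\sigma t}$, for some $\delta_0>0$. By $L^1$ contraction, it is at squared $L^2$ distance at most $2M$ from the entropy solution issued from $\rho^0$. If $\delta<\delta_0/4$ and $t>8M/\delta_0$, the latter solution lies outside the closed set \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We may assume that $J$ is positive somewhere, so that $\hat J>0$ on $(0,1)$. Since $J$ is not concave, there is $r$ with $J(r)<\hat J(r)$. By Lemma \ref{lem:pairs}(a) we can take $\gamma\in(J^*(r),\hat J(r))$. Make the second choice and put $\gamma'=\kappa\gamma+(1-\kappa)\hat J(r)<\hat J(r)$. Fix $(\rho_-,\rho_+)\in(0,1)^2$ so close to $(1,0)$ that the concave envelope $\tilde J$ of $J$ on $[\rho_+,\rho_-]$ satisfies $\tilde J(r)>\gamma'$. Then fix $R$ as in Proposition \ref{prop:main}(i).

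For $t>M$ and large $A$, consider the continuous functional
\begin{equation*}
H(u)=-A(\rho_--r)-J(\rho_-)t+\max_{|y|\le A}\int_{-A}^y(u(x)-r)\,dx .
\end{equation*}
By Lemma \ref{lem:far} and the law of large numbers at time $0$,
\begin{equation*}
\Big|H(\zeta_N(\cdot,t))-N^{-1}\max_{|x|\le AN}h_x(Nt)\Big|\le M+o(1)
\end{equation*}
in probability. So every limit point is concentrated on the closed set $\{H\ge-\gamma't-M\}$. For the entropy solution issued from $S_0$, the maximum is attained at $y=t\tilde J'(r)$, and
\begin{equation*}
H=-A(\rho_--r)-J(\rho_-)t+\int_r^{\rho_-}\big(A+t\tilde J'(\rho)\big)d\rho=-\tilde J(r)t .
\end{equation*}
By $L^1$ contraction, the entropy solution issued from $\rho^0$ has $H\le-\tilde J(r)t+2M$. It lies outside the closed set above as soon as $(\tilde J(r)-\gamma')t>3M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
We have $J^*(r)\le\hat J(r)\to0$ as $r\to0$. So we can choose $r$ and $\gamma$ with $J^*(r)<\gamma<\min\{\delta,\max J\}$. Proposition \ref{prop:main}(ii) gives (a) with the first choice and (b) with the second.
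\end{proof}

Sections \ref{sec:currents} and \ref{sec:local} contain the proof of Lemma \ref{lem:far} and estimates that hold for all lattice gases. Proposition \ref{prop:stab} is proved in Section \ref{sec:stab}. We construct the fields $E^R$ in Section \ref{sec:rates} and prove Proposition \ref{prop:main} in Section \ref{sec:max}. Section \ref{sec:example} treats the example; it does not use Sections \ref{sec:rates} and \ref{sec:max}.

\section{Microscopic currents}\label{sec:currents}

If $c^\pm\le B$, the number of jumps across a bond up to time $t$ is dominated by a Poisson variable of mean $Bt$. Hence, for any sequence of sites $x_N$,
\begin{equation}\label{eq:poisson}
\PP_N\Big(\sup_{s\le Nt}|W_{x_N}(s)|\le2BNt\Big)\to1 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:far}]
The rates are bounded and of finite range, so dependence travels with finite speed in the graphical construction. That is, there is $V$ such that, with probability tending to $1$, the jumps across a given bond up to time $Nt$ are determined by the clocks and the initial values within distance $VNt$. For $A>M+Vt$ we may therefore consider $W_0$ for the stationary process with law $\nu_\rho$, $\rho=\rho_\pm$.

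The variables $W_0(Nt)/N$ have mean $J(\rho)t$ and are bounded in $L^2$. For $y=\lceil3VNt\rceil$, the variables $W_0(Nt)$ and $W_y(Nt)$ have the same law and are asymptotically independent. Their difference is $\sum_{0<x\le y}(\eta_x(Nt)-\eta_x(0))$, which is $O(\sqrt N)$ in $L^2$. So any limit of $W_0(Nt)/N$ in law is almost surely equal to an independent copy of itself. It is thus the constant $J(\rho)t$.
\end{proof}

Let $\nu^y$ be the product measure with density $\rho_-$ on $x\le y$ and $\rho_+$ on $x>y$. The next identity is the form of the second law that we use.

\begin{lem}\label{lem:identity}
With the notation \eqref{eq:lambda}, for every $y\in\Z$, $t\ge0$ and bounded measurable $f$,
\begin{equation*}
\E_{\nu^0}\big[e^{\lambda(h_y(t)+\bar Jt)}f(\eta(t))\big]=\int f\,d\nu^y .
\end{equation*}
\end{lem}

\begin{proof}
Take the covariance under $\nu_\rho$ of both sides of \eqref{eq:grad} with $\sum_xx\eta_x$. The left side gives $\chi\av E$. The right side gives $\sum_x\operatorname{Cov}(\eta_x,\Theta)=\chi\av\Theta'$. Thus $\av\Theta'=J/\chi$, and $\av\Theta(\rho_+)-\av\Theta(\rho_-)=-\lambda\bar J$.

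The semigroup $f\mapsto\E_\eta[e^{-\lambda W_0(t)}f(\eta(t))]$ has generator
\begin{equation*}
L^\lambda f=Lf+c_0\big(e^{\lambda(\eta_1-\eta_0)}-1\big)f(\eta^{0,1}).
\end{equation*}
This is a bounded perturbation of $L$, so the local functions are a core. The exchange at $x\ne0$ preserves $\nu^0$, while $\nu^0(\eta^{0,1})/\nu^0(\eta)=e^{\lambda(\eta_1-\eta_0)}$. For local $f$ and large $n$, a change of variables and \eqref{eq:tele} give
\begin{equation*}
\int L^\lambda f\,d\nu^0=\sum_{|x|\le n}\int f\,\big[c_x(\eta^{x,x+1})-c_x(\eta)\big]d\nu^0=\int f\,\big[\tau_{n+1}\Theta-\tau_{-n}\Theta\big]d\nu^0 .
\end{equation*}
By independence this equals $-\lambda\bar J\int fd\nu^0$, which proves the case $y=0$. Finally, $\lambda r=\log\frac{1-\rho_+}{1-\rho_-}$ by the definition of $\bar\rho$. So $d\nu^y/d\nu^0=e^{\lambda(h_y-h_0)}$, and the general case follows.
\end{proof}

\begin{rem}
Take $f=1$ and $\rho_->\rho_+$. By Markov's inequality, in any lattice gas started from the step, the maximum of the height decreases at speed at least $\bar J$. So the condition $\gamma>J^*(r)$ in Proposition \ref{prop:main} cannot be replaced by a lower threshold.
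\end{rem}

\section{Local equilibrium}\label{sec:local}

\begin{lem}\label{lem:static}
For every local function $U$ and $\delta>0$, there are $k$ and a function $\phi$ of $\eta_{-k},\dots,\eta_{k+1}$ such that
\begin{equation*}
\min\av U-\delta\le U-\sum_{|z|\le k}\nabla_z\phi\le\max\av U+\delta .
\end{equation*}
\end{lem}

\begin{proof}
The generator $\sum_{|z|\le k}\nabla_z$ is symmetric and irreducible on each set of configurations of $\{-k,\dots,k+1\}$ with a given number of particles. So $\phi$ can be chosen such that $U-\sum_z\nabla_z\phi$ is the average of $U$ over that set. Comparing sampling with and without replacement, this average is within $O(1/k)$ of the value of $\av U$ at the density of the block.
\end{proof}

We call a finite family of bounded local functions $V_z(t,\eta)$, continuous in $t$, \emph{antisymmetric} if $V_z(t,\eta^{z,z+1})=-V_z(t,\eta)$. Functions of the form $V_z=\nabla_z\psi_z$ are an example. For the open system we also require that $1\le z<N$ and that $V_z$ depends only on $\eta_1,\dots,\eta_N$, and we use microscopic time.

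\begin{lem}\label{lem:fk}
Suppose that $c^\pm\le B$, $c^++c^-\ge1/B$ and $|\Theta|\le B$. Consider the process on $\Z$ started from $\nu^0$, with $\rho_\pm\in(0,1)$, or the open process started from $\nu_{1/2}$. If $(V_z)$ is antisymmetric and $\sum_zV_z^2\le\alpha^2$, then
\begin{equation*}
\E\exp\Big\{\frac1\alpha\int_0^t\sum_zV_z(s,\eta(s))\,ds\Big\}\le e^{Ct}.
\end{equation*}
The constant $C$ depends only on $B$ and $\rho_\pm$ in the first case, and only on $B$ in the second. In particular it does not depend on the range of the rates.
\end{lem}

\begin{proof}
We may take $\alpha=1$. In the first case it suffices to prove the bound on large rings, with the initial product measure $\pi$ of density $\rho_-$ on one half and $\rho_+$ on the other. In the second case let $\pi=\nu_{1/2}$. Call a bond \emph{good} if it joins two sites of the system with the same density under $\pi$. Exactly two bonds are not good.

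Write $\mathcal L$ for the generator, possibly time dependent, and use the norm of $L^2(\pi)$. By the Feynman--Kac equation and Gronwall's lemma, it suffices to prove that
\begin{equation*}
\int f\Big(\mathcal L+\sum_zV_z\Big)f\,d\pi\le C\|f\|^2 .
\end{equation*}
Symmetrizing the rates of the good bonds, we get
\begin{equation*}
\int f\mathcal Lf\,d\pi\le-\frac1{4B}\sum_{z\text{ good}}\|\nabla_zf\|^2+\frac12\int f^2\,\mathcal L^*1\,d\pi .
\end{equation*}
By \eqref{eq:tele}, the contributions of consecutive good bonds to $\mathcal L^*1$ telescope. For the open system one averages \eqref{eq:tele} over $\xi$. The other two bonds give bounded terms, so $\mathcal L^*1\le C$. For a good bond, antisymmetry and the Schwarz inequality give
\begin{equation*}
\int V_zf^2d\pi=-\frac12\int V_z\nabla_z(f^2)\,d\pi\le\|\nabla_zf\|\,\|V_zf\|\le\frac1{4B}\|\nabla_zf\|^2+B\|V_zf\|^2 .
\end{equation*}
For the other bonds we use $|V_z|\le1$. Summing over $z$ finishes the proof.
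\end{proof}

For a profile of width $M$ with $\rho_\pm\in(0,1)$, the initial law has density at most $e^{C(MN+1)}$ with respect to $\nu^0$, where $C$ depends only on $\rho_\pm$. Any initial law of the open system has density at most $2^N$ with respect to $\nu_{1/2}$. So the bounds obtained from Lemmas \ref{lem:identity} and \ref{lem:fk} extend to these initial laws at the price of these factors.

\section{Stability of the shock}\label{sec:stab}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
The constants $C,C_1,c>0$ below depend only on $J$ and $\rho_\pm$. Fix $t>M/\delta$. By \eqref{eq:hyp}, Lemma \ref{lem:identity} and a union bound over $y$, for each $s\in(M,t]$ and any events $\mathcal B_N$,
\begin{equation}\label{eq:dom}
\PP_N\big(\eta(Ns)\in\mathcal B_N\big)\le e^{C_1\delta tN}\sum_{|y|\le AN}\nu^y(\mathcal B_N)+o(1).
\end{equation}

\emph{Shape.} Put $\alpha^2=C_1\delta t$. Let $u$ be such that $\|u-S_y\|_2>\alpha$ for all $y\in[-A,A]$. For each such $y$ there is $\vf\in\mathcal C_c(\R)$ with $\|\vf\|_2=1$ and $\int\vf\,(u-S_y)>\alpha$. This inequality persists in a neighbourhood of $(u,y)$. By Hoeffding's inequality, for all $x\in\Z$,
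\begin{equation*}
\nu^x\Big(\int\vf\,(\zeta_N-S_{x/N})>\alpha\Big)\le e^{-2N\alpha^2}.
\end{equation*}
Since $[-A,A]$ is compact, $u$ has an open neighbourhood $O$ with $\nu^x(\zeta_N\in O)\le e^{-2N\alpha^2}$ for all $|x|\le AN$. By \eqref{eq:dom}, no limit point charges $O$. Hence, under any limit point, almost surely
\begin{equation}\label{eq:shape}
\|u-S_y\|_2^2\le C_1\delta t\quad\text{for some }y .
\end{equation}

\emph{Position.} Take a smooth $\vf:\R\to[0,1]$, equal to $1$ on $[-t,t]$ and to $0$ outside $[-2t,2t]$, with $|\vf'|\le2/t$. For a local function $f$ write
\begin{equation*}
G_s(f)=\frac1N\sum_x\vf'\Big(\frac xN-\sigma s\Big)\tau_xf .
\end{equation*}
By Dynkin's formula, up to terms that vanish in probability,
\begin{equation}\label{eq:mass}
\int\vf(x-\sigma t)\zeta_N(x,t)\,dx-\int\vf(x)\rho^0(x)\,dx=\int_0^tG_s\big(j_0-\ell(\eta_0)\big)(\eta(Ns))\,ds .
\end{equation}
Fix a local function $q$ with $\av q=J-\ell$, depending only on $J$ and $\rho_\pm$. The function $U=j_0-\ell(\eta_0)-q$ has $\av U\equiv0$. By Lemma \ref{lem:static}, up to an arbitrarily small uniform error, $G_s(U)$ is the sum of an antisymmetric family with $\sum_zV_z^2=O(1/N)$. By Lemma \ref{lem:fk}, applied to $\pm V_z$, its integral over $s\in[0,t]$ vanishes in probability. So we may replace $j_0-\ell(\eta_0)$ by $q$ in \eqref{eq:mass}.

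Since $\av q(\rho_\pm)=0$, the mean of $G_s(q)$ under $\nu^y$ is $O(1/N)$, uniformly in $y$. By the bounded differences inequality, $\nu^y(|G_s(q)|>\xi)\le2e^{-cNt\xi^2}$ for fixed $\xi>0$ and large $N$. Then \eqref{eq:dom} shows that, for each $s\in(M,t]$, we have $|G_s(q)(\eta(Ns))|\le C\sqrt\delta$ with probability tending to $1$. Moreover $|G_s(q)|\le C$ and $M<\delta t$. By dominated convergence and \eqref{eq:mass}, under any limit point, almost surely
\begin{equation*}
\Big|\int\vf(x-\sigma t)\,(u-S_{\sigma t})(x)\,dx\Big|\le C\sqrt\delta\,t .
\end{equation*}
By \eqref{eq:shape} and the Schwarz inequality, the same bound holds with $S_y$ in place of $u$. The left side is then at least $|\rho_--\rho_+|\min\{|y-\sigma t|,t\}$. For small $\delta$ this forces $|y-\sigma t|\le C\sqrt\delta\,t$. Together with \eqref{eq:shape}, this proves the proposition.
\end{proof}

\section{Construction of the rates}\label{sec:rates}

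\subsection{Gradient fields}

For $i\in\{0,1\}$, let $\eta^{(i)}$ be the configuration in which the sites $0$ and $1$ are merged into a single site with value $i$:
\begin{equation*}
\eta^{(i)}_z=\eta_z\ \ (z<0),\qquad\eta^{(i)}_0=i,\qquad\eta^{(i)}_z=\eta_{z+1}\ \ (z>0).
\end{equation*}
For a local function $g$ of $\eta_1,\eta_2,\dots$, define
\begin{equation*}
E^g=\sum_{y<0}\big[\tau_yg(\eta^{(1)})-\tau_yg(\eta^{(0)})\big],\qquad
[g]=\|g\|_\infty+\max_{i,\eta}\sum_{y<0}\big|\tau_yg(\eta^{(i)})-\tau_yg(\eta)\big| .
\end{equation*}
Both sums have finitely many non-zero terms. Gradient rates with polynomial mean are well known, and Bernstein polynomials are used to build such rates in \cite{Nahum}. We need bounds that do not depend on the degree.

\begin{lem}\label{lem:field}
\begin{enumerate}[(a)]
\item $E^g$ is a gradient field, $\av{E^g}=\av g'$ and $|E^g|\le2[g]$. It has a potential bounded by $[g]$.
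\item For every polynomial $q$ there is $g$ with $\av g'=q$ and $[g]\le4\max_{[0,1]}|q|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Clearly $E^g$ does not depend on $\eta_0,\eta_1$, and $|E^g|\le2[g]$. The identity $\av{E^g}=\av g'$ is Russo's formula. Note that $\eta^{(\eta_1)}$ is $\eta$ with site $0$ deleted, and $\eta^{(\eta_0)}$ is $\eta$ with site $1$ deleted. Put $g^\flat=\sum_{y<0}[\tau_yg(\eta^{(\eta_1)})-\tau_yg(\eta)]$. Then
\begin{equation*}
\tau_1g^\flat=\sum_{y\le0}\big[\tau_yg(\eta^{(\eta_0)})-\tau_yg(\eta)\big],
\end{equation*}
and the term $y=0$ equals $\tau_1g-g$. Therefore
\begin{equation*}
(\eta_1-\eta_0)E^g=\sum_{y<0}\big[\tau_yg(\eta^{(\eta_1)})-\tau_yg(\eta^{(\eta_0)})\big]=g^\flat-\tau_1g^\flat+\tau_1g-g .
\end{equation*}
So $\Theta=g-g^\flat$ is a potential.

(b) For large $m$ write $q(\rho)=\sum_{k<m}q_k\binom{m-1}k\rho^k(1-\rho)^{m-1-k}$. For $q=\rho^d$ we have $q_k=\binom kd/\binom{m-1}d$. By linearity, $q_k-q(k/m)\to0$ uniformly in $k$ as $m\to\infty$. Let
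\begin{equation*}
g=\frac1m\sum_{0\le k<\eta_1+\dots+\eta_m}q_k .
\end{equation*}
Then $\av g'=q$. Passing from $\eta$ to $\eta^{(i)}$ affects at most $m$ of the blocks with $y<0$, and it changes each block sum by at most $2$. Hence $[g]\le3\max_k|q_k|$.
\end{proof}

\subsection{The fields $E^R$}

Fix $J$, $r$ and $\gamma$ as in Proposition \ref{prop:main}. Take $\gamma_0\in(J^*(r),\gamma)$. In this section and the next,
\begin{equation*}
\delta=(\gamma-\gamma_0)/30 .
\end{equation*}
The assumption $\gamma_0>J^*(r)$ enters only through the following lemma, proved in the appendix.

\begin{lem}\label{lem:Gamma}
There is a smooth function $\Gamma$ on $[0,\infty)^2$, with bounded support, such that
\begin{gather}
r\,\partial_1\Gamma-(1-r)\,\partial_2\Gamma\le0,\label{eq:G1}\\
J(\rho)-\chi(\rho)\frac d{d\rho}\Gamma\big(-\log(1-\rho),-\log\rho\big)\le\gamma_0,\qquad0<\rho<1.\label{eq:G2}
\end{gather}
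\end{lem}

We write $\partial\Gamma=(\partial_1\Gamma,\partial_2\Gamma)$ and use the $\ell^1$ norm on $\R^2$. Fix $Q\ge1$ such that $|\partial\Gamma|\le Q$ everywhere and $\Gamma(z)=0$ for $|z|\ge Q$. Fix $K\ge2$ with $2Q/K\le\delta$. For an integer $n$ let
\begin{equation*}
X=\sum_{k=1}^n\frac{\eta_1\cdots\eta_k}k,\qquad Y=\sum_{k=1}^n\frac{(1-\eta_1)\cdots(1-\eta_k)}k,\qquad Z=(X,Y).
\end{equation*}
The means of $X$ and $Y$ are Taylor polynomials of the two logarithms in \eqref{eq:G2}, and
\begin{equation}\label{eq:XY}
\chi\av X'=\rho-\rho^{n+1},\qquad\chi\av Y'=-(1-\rho)+(1-\rho)^{n+1}.
\end{equation}
Let $\Phi_n=\Gamma(\av X,\av Y)$. As $n\to\infty$, $\chi\Phi_n'$ converges to the term subtracted in \eqref{eq:G2}, uniformly on compact subsets of $(0,1)$. For large $n$, both functions vanish in fixed neighbourhoods of $0$ and $1$, because $\Gamma$ has bounded support. So we can fix $n$ such that
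\begin{equation}\label{eq:n}
J-\chi\Phi_n'\le\gamma_0+\delta\ \text{ on }[0,1],\qquad\frac{2Q^2e^K}{\log n}\le\delta .
\end{equation}

From now on, $O(1/R)$ is uniform in $\eta$, with a constant that may depend on everything fixed before $R$. Define
\begin{equation*}
Z^R_y=\frac1R\sum_{z=y}^{y+R-1}\tau_zZ,\qquad g_R=\Gamma(Z^R_0),\qquad b_x=(b_x^1,b_x^2)=\frac1R\sum_{y=x-R+1}^x\partial\Gamma(Z_y^R).
\end{equation*}
The coefficients $b_x$ are bounded and vary slowly:
\begin{equation}\label{eq:slow}
|b_x|\le Q,\qquad|b_{x+1}-b_x|\le2Q/R .
\end{equation}

\begin{lem}\label{lem:kac}
We have $\sup_R[g_R]<\infty$ and $E^{g_R}=b_0^1E^X+b_0^2E^Y+O(1/R)$. Moreover $\av{E^{g_R}}\to\Phi_n'$ uniformly on $[0,1]$.
\end{lem}

\begin{proof}
The vector $\tau_zZ(\eta^{(i)})$ equals $\tau_zZ(\eta)$ for $z<-n$ and $\tau_{z+1}Z(\eta)$ for $z\ge0$. Hence $Z^R_y(\eta^{(i)})-Z^R_y(\eta)$ is $O(1/R)$, and it vanishes for $y\le-R-n$. This bounds $[g_R]$.

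The difference $Z_y^R(\eta^{(1)})-Z^R_y(\eta^{(0)})$ equals $R^{-1}(E^X,E^Y)$ for $-R\le y\le-n$. It is $O(1/R)$ for at most $2n$ other values of $y$, and zero for the rest. Taylor's formula now gives the expansion of $E^{g_R}$. Finally, the variance of $Z^R_y$ under $\nu_\rho$ is $O(1/R)$. So $b_0\to\partial\Gamma(\av X,\av Y)$ in $L^1(\nu_\rho)$, uniformly in $\rho$, and the last claim follows.
\end{proof}

It remains to adjust the flux exactly. By the Weierstrass theorem and Lemma \ref{lem:field}, there is a local function $g$, independent of $R$, with $|\av g'-J/\chi+\Phi_n'|\le\delta$. For large $R$, the polynomial $J/\chi-\av g'-\av{g_R}'$ is bounded by $2\delta$ on $[0,1]$. It therefore equals $\av{\tilde g_R}'$ for some $\tilde g_R$ with $[\tilde g_R]\le8\delta$. For these $R$ we set
\begin{equation*}
E^R=E^g+E^{g_R}+E^{\tilde g_R}.
\end{equation*}
Then $\chi\av{E^R}=J$. The fields $E^R$ and their potentials $\Theta^R$ are bounded uniformly in $R$.

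\subsection{The current}

Let $f_0=E^g\eta_0(1-\eta_1)$. By \eqref{eq:n}, $\av{f_0}\le\gamma_0+2\delta$. Let $I^1$ and $I^0$ be the indicators that $\eta_1,\dots,\eta_{n+1}$ are all equal to $1$, respectively to $0$, and put $I=I^1+I^0$. By \eqref{eq:XY},
\begin{equation*}
E^X\eta_0(1-\eta_1)=\eta_1-I^1+f_1,\qquad E^Y\eta_0(1-\eta_1)=-(1-\eta_1)+I^0+f_2,
\end{equation*}
where $f_1,f_2$ are local functions with $\av{f_1}\equiv\av{f_2}\equiv0$. Put $v_x=b_x^1+b_x^2$. By \eqref{eq:G1},
\begin{equation*}
b^1_0\eta_1-b^2_0(1-\eta_1)=v_0(\eta_1-r)+rb_0^1-(1-r)b_0^2\le v_0(\eta_1-r).
\end{equation*}
Since $|E^{\tilde g_R}|\le16\delta$, Lemma \ref{lem:kac} gives, for large $R$ and all $\eta$,
\begin{equation}\label{eq:current}
\tau_x\big[E^R\eta_0(1-\eta_1)\big]\le\tau_xf_0+v_x(\eta_{x+1}-r)+|b_x|\tau_xI+b_x^1\tau_xf_1+b_x^2\tau_xf_2+17\delta .
\end{equation}
The term $v_x(\eta_{x+1}-r)=v_x(h_{x+1}-h_x)$ is the horizontal transport described in the introduction.

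\section{The maximum of the height function}\label{sec:max}

In this section $j_x$ is the current of the gas \eqref{eq:rates}. The field of this gas is $(1-\kappa)E+\kappa E^R$. So its flux is $J$, and it satisfies the hypotheses of Lemma \ref{lem:fk} with $B$ independent of $R$. By \eqref{eq:grad},
\begin{equation}\label{eq:jR}
j_0=f+\kappa E^R\eta_0(1-\eta_1)-\kappa\theta(\tau_1-1)(\Theta^R-\Theta),
\end{equation}
where $f$ is a local function independent of $R$, with $\av f=(1-\kappa)J$.

Let $\Lambda=\{x_-,\dots,x_+\}$ be an interval with $|\Lambda|\ge R$. We smooth the maximum over $\Lambda$ by setting
\begin{equation*}
\beta=\frac KR,\qquad F=\frac1\beta\log\sum_{x\in\Lambda}e^{\beta h_x},\qquad w_x=e^{\beta(h_x-F)} .
\end{equation*}
The weights $w_x$, $x\in\Lambda$, sum to one and depend only on $\eta_{x_-+1},\dots,\eta_{x_+}$. They satisfy $w_x\le e^{\beta|x-y|}w_y$. Each $x\in\Lambda$ lies in a subinterval of $\Lambda$ with $\lceil1/\beta\rceil$ sites, so $w_x\le3\beta$. Summing by parts, for any bounded sequence $u_x$ we get
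\begin{equation}\label{eq:sbp}
\Big|\sum_{x\in\Lambda}w_x(u_{x+1}-u_x)\Big|\le C\beta\sup_x|u_x| .
\end{equation}
For $m\in\R$ let $J_m=\max_\rho[J(\rho)-m(\rho-r)]$.

\begin{lem}\label{lem:drift}
Fix $m\in\R$. For all large $R$ and every $\Lambda$ with $|\Lambda|\ge R$, there is an antisymmetric family $V_z$, $x_-<z<x_+$, of functions of $\eta_{x_-+1},\dots,\eta_{x_+}$, such that for all $\eta\in\Omega$
\begin{equation*}
\sum_{x\in\Lambda}w_xj_x\le(1-\kappa)J_m+\kappa(\gamma_0+24\delta)+\sum_zV_z+\frac2\beta\sum_{x=x_\pm}\big(\kappa|b_x|+|m|\big)w_x .
\end{equation*}
Moreover $\sum_zV_z^2\le C/R$, with $C$ independent of $R$ and $\Lambda$.
\end{lem}

\begin{proof}
We insert \eqref{eq:current} in \eqref{eq:jR} and estimate each term. By \eqref{eq:sbp}, the last term of \eqref{eq:jR} contributes $O(1/R)$.

\emph{Transport.} We have $w_{x+1}-w_x=\beta w_x(\eta_{x+1}-r)+O(\beta^2)w_x$. Summing by parts and using \eqref{eq:slow},
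\begin{equation*}
\sum_{x\in\Lambda}w_xv_x(\eta_{x+1}-r)\le\frac{2Q}K+\frac2\beta\sum_{x=x_\pm}|b_x|w_x+O(1/R),
\end{equation*}
and $2Q/K\le\delta$. In the same way,
\begin{equation*}
\Big|\sum_{x\in\Lambda}w_x(\eta_{x+1}-r)\Big|\le\frac2\beta\sum_{x=x_\pm}w_x+O(1/R).
\end{equation*}

\emph{Full and empty blocks.} Let $\Delta_y=\{y,\dots,y+R-1\}$. Since $X+Y\ge I\log n$, we have $R^{-1}\sum_{x\in\Delta_y}\tau_xI\le Q/\log n$ whenever $\partial\Gamma(Z_y^R)\ne0$. Therefore
\begin{equation*}
\sum_{x\in\Lambda}w_x|b_x|\tau_xI\le\sum_y\frac{|\partial\Gamma(Z^R_y)|}R\sum_{x\in\Lambda\cap\Delta_y}w_x\tau_xI\le\frac{Q^2}{\log n}\sum_{y:\,\Lambda\cap\Delta_y\ne\emptyset}\ \max_{x\in\Lambda\cap\Delta_y}w_x .
\end{equation*}
If $\Delta_y$ meets $\Lambda$, then one of its endpoints lies in $\Lambda$, and the maximum is at most $e^K$ times the weight of that endpoint. So the last sum is at most $2e^K$. By \eqref{eq:n}, the whole expression is at most $\delta$.

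\emph{Mean zero terms.} For $i=1,2$ let $\bar f_i=k_0^{-1}\sum_{0\le z<k_0}\tau_zf_i$. Since $\av{f_i}\equiv0$, we can fix $k_0$ such that $Q\av{|\bar f_1|+|\bar f_2|}\le\delta$ on $[0,1]$. By \eqref{eq:sbp} and \eqref{eq:slow},
\begin{equation*}
\sum_{x\in\Lambda}w_xb_x^i\tau_xf_i=\sum_{x\in\Lambda}w_xb_x^i\tau_x\bar f_i+O(1/R)\le Q\sum_{x\in\Lambda}w_x\tau_x|\bar f_i|+O(1/R).
\end{equation*}

Collecting these bounds, $\sum_xw_xj_x$ is at most the boundary term in the statement plus
\begin{equation*}
\sum_{x\in\Lambda}w_x\tau_xU+19\kappa\delta+O(1/R),\qquad U=f-(1-\kappa)m(\eta_1-r)+\kappa\big(f_0+Q|\bar f_1|+Q|\bar f_2|\big).
\end{equation*}
The local function $U$ does not depend on $R$, and $\av U\le(1-\kappa)J_m+\kappa(\gamma_0+3\delta)$.

\emph{Local equilibrium.} Apply Lemma \ref{lem:static} to $U$ with accuracy $\kappa\delta$, and let $k,\phi$ be as given there. Set
\begin{equation*}
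V_z=\nabla_z\Big(\sum_{x:\ |x-z|\le k,\ x_-+k<x<x_+-k}w_x\tau_x\phi\Big).
\end{equation*}
An exchange at $z$ changes only $h_z$, by at most one, so $|\nabla_zw_x|\le C\beta w_x$. The omitted values of $x$ near the ends of $\Lambda$ have total weight $O(1/R)$. Hence
\begin{equation*}
\sum_{x\in\Lambda}w_x\tau_xU\le(1-\kappa)J_m+\kappa(\gamma_0+4\delta)+\sum_zV_z+O(1/R).
\end{equation*}
Also $|V_z|\le Cw_z$, so $\sum_zV_z^2\le C\max_zw_z\le C'/R$. For large $R$ the terms $O(1/R)$ add up to at most $\kappa\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The function $F$ is convex in $h$, with partial derivatives $w_x$. Since $h_x(t)=h_x(0)-W_x(t)$, in microscopic time we have
\begin{equation}\label{eq:F}
F(t)-F(0)\ge-\sum_{x\in\Lambda}\int_0^tw_x(s-)\,dW_x(s)=-\int_0^t\sum_{x\in\Lambda}w_xj_x\,ds-\mathcal M(t),
\end{equation}
where $\mathcal M$ is a martingale with $\E\mathcal M(t)^2\le Bt$. If $0\in\Lambda$, then $F(0)\ge h_0(0)=0$.

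(i) Take $\Lambda=\{-AN,\dots,AN\}$. Let $m$ be the slope of a supporting line of $\hat J$ at $r$, so that $J_m=\hat J(r)$. Since $\rho_+<r<\rho_-$, the initial height decreases linearly in both directions. By \eqref{eq:poisson}, if $A$ is large then with probability tending to $1$ we have $h_{\pm AN}(s)\le h_0(s)-N$ for all $s\le Nt$. On this event $w_{\pm AN}\le e^{-\beta N}$, so the boundary term in Lemma \ref{lem:drift} is negligible. By Lemma \ref{lem:fk},
\begin{equation*}
\PP_N\Big(\int_0^{Nt}\sum_zV_z\,ds\ge\kappa\delta Nt\Big)\le\exp\big\{C(MN+1)+CNt-c\sqrt R\,Nt\big\},
\end{equation*}
where $C,c>0$ do not depend on $R$, $A$, $t$ or the profile. If $c\sqrt R>2C$, this tends to zero for all $t>M$. Then \eqref{eq:F} shows that, with probability tending to $1$,
\begin{equation*}
F(Nt)\ge-\big[(1-\kappa)\hat J(r)+\kappa(\gamma_0+26\delta)\big]Nt .
\end{equation*}
Since $F\le\max_\Lambda h+\beta^{-1}\log|\Lambda|$ and $\gamma=\gamma_0+30\delta$, claim (i) follows.

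(ii) Take $\Lambda=\{0,\dots,N\}$ and $m=0$, so that $J_m=\max J$. Formula \eqref{eq:F} holds with $j_x$ replaced by $\E_\xi[j_x(\eta\oplus\xi)]$. The functions $w_x$ and $V_z$ do not depend on $\xi$, so we may average the inequality of Lemma \ref{lem:drift} over $\xi$. Its boundary term is at most $6\kappa(|b_0|+|b_N|)$.

Suppose that $\xi_x=1$ for $-R<x\le0$ and $\xi_x=0$ for $N<x\le N+R+n$. Under \eqref{eq:bd} this fails with probability at most $(2R+n)\omega$. For $-R<y\le0$, the window $\Delta_y$ then contains at least $|y|-n+1$ sites $z$ with $\tau_zX\ge\log n$. So $\partial\Gamma(Z_y^R)\neq0$ for at most $QR/\log n+n$ of these $y$. The same argument, with $Y$, applies at the right end. Hence
\begin{equation*}
6\,\E_\xi\big[|b_0|+|b_N|\big]\le12Q\Big(\frac Q{\log n}+\frac nR+(2R+n)\omega\Big)\le3\delta,
\end{equation*}
by \eqref{eq:n} and $K\ge2$, if we take first $R$ large and then $\omega$ small.

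Let $t_N=N^{1+a}T$. By Lemma \ref{lem:fk}, the probability that $\int_0^{t_N}\sum_zV_z\,ds\ge\kappa\delta t_N$ is at most $2^N\exp\{(C-c\sqrt R)t_N\}$. This tends to zero if $R$ is large. So, with probability tending to $1$,
\begin{equation*}
F(t_N)\ge-\big[(1-\kappa)\max J+\kappa(\gamma_0+29\delta)\big]t_N .
\end{equation*}
Since $F(t_N)=h_0(t_N)+O(N)=-\mathcal J_Nt_N+O(N)$, claim (ii) follows.
\end{proof}

\section{The example}\label{sec:example}

For part (a) we look at the process from its leftmost particle, as is classical for the ASEP \cite{Fer}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
(a) Put $\rho=1-\ve$. Let $y(t)$ be the position of the leftmost particle, and let $\xi_x(t)=\eta_{y(t)+x}(t)$ for $x\ge1$. At time $0$, the law of $\xi$ is the Bernoulli measure $\nu$ of density $\rho$. We claim that $\nu$ is invariant.

The generator $\mathcal L$ of $\xi$ consists of the exchanges at the bonds $x\ge1$, with $\xi_0=1$, and of two bounded terms. The leftmost particle jumps to the right at rate $(1-\xi_1)(\ve+1-\xi_2)$, and $\xi$ becomes $(\xi_2,\xi_3,\dots)$. It jumps to the left at rate $\ve$, and $\xi$ becomes $(0,\xi_1,\xi_2,\dots)$. The local functions are a core. For local $f$, using $\nu(\xi_1=0)=\ve$,
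\begin{align*}
\int(1-\xi_1)(\ve+1-\xi_2)f(\xi_2,\xi_3,\dots)\,d\nu&=\int\ve(\ve+1-\xi_1)f\,d\nu,\\
\int\ve f(0,\xi_1,\dots)\,d\nu&=\int(1-\xi_1)f\,d\nu .
\end{align*}
By \eqref{eq:tele}, the bonds $x\ge1$ contribute $\int(\av\Theta(\rho)-\tau_1\Theta)f\,d\nu$. By \eqref{eq:extheta}, $\av\Theta(\rho)=\ve(1-\ve)$ and $\tau_1\Theta=\xi_2(1-\xi_1)$. So $\int\mathcal Lf\,d\nu$ is the integral of $f$ against
\begin{equation*}
\ve(1-\ve)-\xi_2(1-\xi_1)+\ve(\ve+1-\xi_1)+(1-\xi_1)-(1-\xi_1)(\ve+1-\xi_2)-\ve=0 .
\end{equation*}
This proves the claim.

Consequently, for every $A$, $\max_{k\le2AN}|\sum_{x=1}^k(\xi_x(Nt)-\rho)|=o(N)$ in probability. Take $A$ large, so that $|y(Nt)|<AN$ with probability tending to $1$. The number of particles in $(-\infty,AN]$ at time $Nt$ is then $\rho(AN-y(Nt))+o(N)$. By Lemma \ref{lem:far} it is also $\rho AN-J(\rho)Nt+o(N)$. Hence $y(Nt)/N\to J(\rho)t/\rho=\sigma t$, and $\zeta_N(\cdot,t)\to S_{\sigma t}$. For $\ve<\frac14$ we have $J<\ell$ on $(\frac12+\ve,1-\ve)$, so \eqref{eq:oleinik} fails.

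(b) The pairs with $\bar\rho=\frac12$ are the symmetric ones, and $\bar J=0$ for all of them. So $(\rho,1-\rho)$ is extremal, with $r=\frac12$ and $\lambda<0$. Fix $s>0$. By \eqref{eq:poisson}, if $A$ is large then with probability tending to $1$ both $h_{-AN}$ and $h_{-AN+1}$ stay above $h_0$ up to time $Ns$.

As long as this holds, the leftmost minimizer $y$ of $h$ on $\{-AN,\dots,AN\}$ satisfies $h_{y-2}>h_y$ and $h_{y-1}>h_y$. This means $\eta_{y-1}=\eta_y=0$. The minimum can increase only through a jump from $y+1$ to $y$. Such a jump has rate at most $\ve+\eta_{y-1}=\ve$, and it raises the minimum by at most $\frac12$. So the total increase is dominated by half a Poisson variable of mean $\ve Ns$. With probability tending to $1$, therefore, $\min_{|y|\le AN}h_y(Ns)\le\ve Ns$.

This is \eqref{eq:hyp} with $|\lambda|\ve$ in place of $\delta$. For small $\ve$, Proposition \ref{prop:stab} gives \eqref{eq:close}. The violation of the entropy condition follows as in the proof of Theorem \ref{thm:shock}.
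\end{proof}

\appendix
\section{Extremal pairs and the function $\Gamma$}

Fix $r\in(0,1)$ and put
\begin{equation*}
P(\rho)=-(1-r)\log(1-\rho)-r\log\rho,\qquad\mu(\rho)=\log\frac\rho{1-\rho}.
\end{equation*}
Then $\chi P'=\rho-r$ and $\chi\mu'=1$. So, for $u\ne u'$, we have $\bar\rho(u,u')=r$ if and only if $P(u)=P(u')$. For $s>s_0:=P(r)$, let $u_-(s)<r<u_+(s)$ be the two solutions of $P=s$. Set
\begin{equation*}
\lambda(s)=\mu(u_+(s))-\mu(u_-(s)),\qquad\bar J(s)=\bar J(u_-(s),u_+(s)).
\end{equation*}
These functions are smooth on $(s_0,\infty)$. Since $J/\chi$ is bounded and $\lambda(s)\to\infty$, the function $\bar J$ extends continuously to $[s_0,\infty]$, with $\bar J(s_0)=J(r)$ and $\bar J(\infty)=0$.

\begin{proof}[Proof of Lemma \ref{lem:pairs}]
(a) The lower bound follows from the two limits above. The upper bound follows by comparing $J$ with a supporting line of $\hat J$ at $r$. If $J(r)<\hat J(r)$, the comparison is strict for every finite $s$. If also $\hat J(r)>0$, it is strict on the whole compact interval $[s_0,\infty]$.

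(b) Suppose $J\ge0$, and take $r$ with $J''(r)>0$. By Jensen's inequality, $\bar J(s)>J(r)\ge0$ for $s>s_0$ close to $s_0$. So the maximum of $\bar J$ is attained in $(s_0,\infty)$. The case $J\le0$ is symmetric. If $J$ changes sign, take $r\in(0,1)$ with $J(r)=0$. Then $\bar J$ vanishes at both ends, so it attains its maximum or its minimum in $(s_0,\infty)$.

(c) We have $\frac d{ds}\mu(u_\pm)=(u_\pm-r)^{-1}$. If $\ell$ is the chord of $J$ between $u_-$ and $u_+$, it follows that
\begin{equation*}
(\lambda\bar J)'=\frac{J(u_+)}{u_+-r}+\frac{J(u_-)}{r-u_-}=\ell(r)\lambda',\qquad\lambda'>0 .
\end{equation*}
At an extremal pair $\bar J'=0$, so $\bar J=\ell(r)$. Since $\bar\rho=r$ and $\ell$ is affine, this says that $\int(J-\ell)\chi^{-1}d\rho=0$. The polynomial $J$ is not affine, so $J-\ell$ takes both signs on $(u_-,u_+)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Gamma}]
Put $k_0=J-\gamma_0$ and
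\begin{equation*}
D_0(s)=\int_{u_-(s)}^{u_+(s)}\frac{k_0}\chi\,d\rho=\lambda(s)\big(\bar J(s)-\gamma_0\big)<0,\qquad s>s_0 .
\end{equation*}
Since $\gamma_0>\max\{J(r),0\}$, there are $s_0<s_1<s_2$ such that $k_0<0$ on $\{P\le s_1\}\cup\{P\ge s_2\}$. Then $D_0'<0$ on $(s_0,s_1]$ and on $[s_2,\infty)$.

We first construct a smooth function $\psi\le1$, with compact support in $(s_0,\infty)$ and equal to $1$ on $[s_1,s_2]$, such that
\begin{equation*}
D(s)=\int_{s_0}^s\psi\,D_0'
\end{equation*}
is non-positive and vanishes for large $s$. On $[s_0,s_2]$ take $0\le\psi\le1$, equal to $0$ near $s_0$ and to $1$ outside a small neighbourhood of $s_0$. Then $D\le0$ on $[s_0,s_1]$. On $[s_1,s_2]$ we have $D=D_0+d$ for a constant $d$, and $D_0+d<0$ there if the neighbourhood is small enough. On $[s_2,\infty)$ set $D=\vartheta\cdot(D_0+d)$, where $\vartheta$ is smooth, non-increasing, equal to $1$ near $s_2$ and to $0$ for large $s$. There $D\le0$ and $D'\ge D_0'$, so $\psi=D'/D_0'\le1$, as required.

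Let $k=\psi(P)k_0$. Wherever $\psi(P)\ne1$ we have $k_0<0$, so $k\ge k_0$. Let $\Phi(\rho)=\int_0^\rho k/\chi$. Then $\Phi(u_+(s))-\Phi(u_-(s))=D(s)$. The function $\Phi$ is constant near $r$ and vanishes near $0$ and $1$.

For $z\in[0,\infty)^2$ put $s=(1-r)z_1+rz_2$, and define
\begin{equation*}
\Gamma(z)=\Phi(u_-(s))+\frac{D(s)}{\lambda(s)}\big(z_1-z_2-\mu(u_-(s))\big)\quad\text{if }s>s_0,\qquad\Gamma(z)=\Phi(r)\quad\text{if }s\le s_0 .
\end{equation*}
This function is constant for $s$ near $s_0$ and vanishes for large $s$. So it is smooth and has bounded support. The operator $r\partial_1-(1-r)\partial_2$ annihilates $s$ and maps $z_1-z_2$ to $1$. The left side of \eqref{eq:G1} is thus $D/\lambda\le0$ for $s>s_0$, and $0$ otherwise.

At $z=(-\log(1-\rho),-\log\rho)$ we have $s=P(\rho)$ and $z_1-z_2=\mu(\rho)$, so that $\Gamma(z)=\Phi(\rho)$. The left side of \eqref{eq:G2} is therefore $J-k\le J-k_0=\gamma_0$.
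\end{proof}

\end{document}
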